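\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\KP}{\operatorname{KP}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}

\begin{document}
\title[The isomorphism problem for simple Kumjian-Pask algebras]{The isomorphism problem for simple Kumjian-Pask algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

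\begin{abstract}
We prove that no algorithm can decide whether the Kumjian-Pask algebras of two finite $2$-graphs are isomorphic, or whether they are Morita equivalent. This holds over every field, even when both algebras are known to be simple and both $C^*$-algebras are known to be $\mathcal{O}_2$. We attach two $2$-graphs to each reversible cellular automaton. If the automaton has finite order, their groupoids are isomorphic. If it has infinite order, the Lie algebra of outer derivations is nilpotent for one Kumjian-Pask algebra and not for the other. Passing to topological full groups, we deduce that the isomorphism problem for finitely presented simple groups is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

Simple Cuntz-Krieger algebras are classified by data that can be computed from the vertex matrix $A$ of a graph. R{\o}rdam showed in \cite{R95} that the cokernel of $I-A^t$, with the class of the unit, is a complete invariant. Adding the sign of $\det(I-A)$ gives a complete invariant for the groupoid of the graph \cite{MM14}; this rests on Franks' classification of shifts of finite type up to flow equivalence \cite{F84}. For the higher-rank graphs of Kumjian and Pask \cite{KP00}, the $C^*$-algebraic picture is similar in rank two. Evans computed the $K$-theory from the two vertex matrices \cite{E08}, and the Kirchberg-Phillips theorem \cite{P00} then classifies the purely infinite simple algebras.

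Classification has been a central aim for Leavitt path algebras since they appeared in \cite{AA05,AMP07}; see the survey \cite{CH24}. Abrams, Louly, Pardo and Smith proved that, for finite graphs, purely infinite simple Leavitt path algebras with the same $K_0$-group and the same determinant are Morita equivalent \cite{ALPS11}. So each $K_0$-group accounts for at most two Morita classes, and the algebraic Kirchberg-Phillips question asks whether the sign matters. Recently Bilich and Dor-On showed that graded Morita equivalence amounts to strong shift equivalence \cite{BD26}, whose decidability is unknown.

The algebras of higher rank are the Kumjian-Pask algebras of \cite{ACaHR13}. Clark and Pangalela extended them to finitely aligned graphs, realised them as Steinberg algebras, and determined which are simple \cite{CP17}. The next problem is to classify the simple ones. Ara and Corti\~nas used Hochschild homology to show that $L_2\otimes L_2$ is not Morita equivalent to the Leavitt algebra $L_2$ \cite{AC13}, so $K$-theory does not suffice. Their argument separates algebras of different ranks. It leaves room for a classification, in each rank, by finer invariants that can still be computed.

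We show that already in rank two there is no such classification. By Theorem~\ref{main}, over any field, isomorphism and Morita equivalence are undecidable for the purely infinite simple Kumjian-Pask algebras of finite $2$-graphs. This is so even for $2$-graphs with at most three vertices whose $C^*$-algebra is $\mathcal{O}_2$. In particular, the isomorphism problem for finitely presented simple algebras is undecidable. Our method needs two colours, and it does not settle the sign question in rank one.

The same examples have a consequence in group theory. Finitely presented simple groups have solvable word problem, which puts them outside the reach of the Adian-Rabin construction (see \cite{Mi92}). In Theorem~\ref{groups} we prove that their isomorphism problem is nevertheless undecidable. We know of no earlier proof of this.

Our source of undecidability is the theorem of Kari and Ollinger that one cannot decide whether a reversible cellular automaton has finite order \cite{KO08}. Belk and Bleak used the companion result for Turing machines to show that the torsion problem in the Brin-Thompson group $2V$ is undecidable \cite{BB17}. In Section~\ref{Section-Leavitt} we make cellular automata act on a Leavitt algebra by folding the line in half, as in the conveyor belt construction of \cite{KR90}. In Section~\ref{Section-labelled} we build a $2$-graph from a directed graph whose edges are labelled by automata, in the spirit of Nasu's textile systems \cite{N95}. This gives two $2$-graphs $\Lambda_\alpha$ and $\Gamma_\alpha$ for each automaton $\alpha$. The second is obtained from the first by inserting two vertices, each of which changes the sign of the determinant.

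In rank one, Franks' theorem says that two such sign changes cancel. In Section~\ref{Section-finite} we show that they cancel here too if $\alpha$ has finite order. We use row and column operations over a group ring, following \cite{F84} and Boyle and Sullivan \cite{BS05}. In Section~\ref{Section-infinite} we show that they do not cancel if $\alpha$ has infinite order, by analysing all derivations of the Kumjian-Pask algebra of $\Lambda_\alpha$. This step is what allows us to exclude isomorphisms that respect no grading, involution or diagonal. We combine the two results in Section~\ref{Section-main}.

Finally, in Section~\ref{Section-groups}, we turn to topological full groups. Their finiteness properties were studied for higher-rank graphs by Li \cite{Li21}. We need an algorithm that produces a presentation, and we obtain one by the method of \cite{B87,FMWZ13}.

\section{Background}

Throughout, $K$ is a field and $\N=\{0,1,2,\dots\}$. Algebras, derivations and equivalences are $K$-linear. For a set $Y$, we write $K[Y]$ for the vector space with basis $Y$. A partial bijection $T$ of $Y$ acts on $K[Y]$, killing the basis vectors outside its domain, and $T^*$ denotes the inverse partial bijection.

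In a directed graph $E$, a path is a sequence of edges $e_1e_2\cdots$ with $s(e_i)=r(e_{i+1})$, and $E^\infty$ is the space of infinite paths.

\subsection{Kumjian-Pask algebras.}
We use the conventions of \cite{CP17} for $2$-graphs. Edges of degree $(1,0)$ are \emph{blue} and edges of degree $(0,1)$ are \emph{red}. All our $2$-graphs are \emph{finite}: they have finitely many vertices and edges, and every vertex is the range of an edge of each colour. A $2$-graph is specified by its coloured skeleton and a bijection, preserving range and source, from the blue-red paths to the red-blue paths. Every such bijection defines a $2$-graph \cite[Section~6]{KP00}. These finite data are the input to our algorithms.

The algebra $\KP_K(\Lambda)$ of a finite $2$-graph has the following finite presentation. It is generated by orthogonal idempotents $s_v$ $(v\in\Lambda^0)$ with sum $1$, and elements $s_e=s_{r(e)}s_es_{s(e)}$ and $s_{e^*}=s_{s(e)}s_{e^*}s_{r(e)}$ for the edges $e$. For edges $e,f$ of one colour,
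\begin{equation}\label{CK}
s_{e^*}s_f=\delta_{e,f}s_{s(e)}\quad\text{and}\quad s_v=\sum_{r(e)=v}s_es_{e^*},
\end{equation}
where the sum is over edges of that colour. Whenever $ef=f'e'$ in $\Lambda$,
\begin{equation}\label{squares}
s_es_f=s_{f'}s_{e'}\quad\text{and}\quad s_{f^*}s_{e^*}=s_{e'^*}s_{f'^*}.
\end{equation}

\subsection{Groupoids.}
The boundary paths of a finite $2$-graph are its infinite paths, and they form the unit space $\Lambda^\infty$ of an ample groupoid $\G_\Lambda$. We call $\Lambda$ \emph{aperiodic} if each vertex is the range of some $x\in\Lambda^\infty$ such that $\lambda x=\mu x$ implies $\lambda=\mu$.

\begin{theorem}[{\cite[Propositions 5.4, 6.3 and 7.1, Corollary 8.3, Theorem 9.4]{CP17}}]\label{CP}
The algebra $\KP_K(\Lambda)$ is isomorphic to the Steinberg algebra of $\G_\Lambda$. If $\Lambda$ is aperiodic and strongly connected, then $\G_\Lambda$ is effective and minimal, $\KP_K(\Lambda)$ is simple, and it acts faithfully on $K[\Lambda^\infty]$, with $s_\lambda$ acting as $x\mapsto\lambda x$.
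\end{theorem}

The \emph{pseudogroup} of $\Lambda$ consists of the homeomorphisms between open subsets of $\Lambda^\infty$ that are locally of the form $\mu x\mapsto\lambda x$. When $\G_\Lambda$ is effective, it is the groupoid of germs of this pseudogroup. The \emph{topological full group} $[[\G_\Lambda]]$ then consists of the homeomorphisms of $\Lambda^\infty$ in the pseudogroup.

\subsection{Derivations.}
For an algebra $\A$, the Lie algebra $\HH^1(\A)$ is the quotient of the derivations of $\A$ by the inner derivations $\ad c=[c,\,\cdot\,]$. It is invariant under derived equivalence \cite{K04}, and hence under Morita equivalence.

\subsection{Cellular automata.}
Let $\Sigma$ be a finite set, and let $\sigma$ be the shift on $\Sigma^\Z$, so $(\sigma x)_i=x_{i+1}$. A \emph{reversible cellular automaton} is a homeomorphism $g$ of $\Sigma^\Z$ that commutes with $\sigma$. These form a group $\Aut(\Sigma^\Z)$. Each $g$ has a \emph{radius} $\rho\geq1$, meaning that $(gx)_i$ is a fixed function of $x_{i-\rho},\dots,x_{i+\rho}$. This function is the \emph{local rule} of $g$. From it, a local rule for $g^{-1}$ can be found by exhaustive search.

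\begin{theorem}[Kari and Ollinger \cite{KO08}]\label{KO}
No algorithm decides, from an alphabet and the local rule of a reversible cellular automaton, whether the automaton has finite order.
\end{theorem}

\section{Cellular automata and Leavitt algebras}\label{Section-Leavitt}

In this section $\Sigma$ is a finite set with at least two elements. Put $X:=\Sigma^\Z$, $\Omega:=\Sigma\times\Sigma$ and $n:=|\Omega|$. We identify $X$ with $\Omega^\N$ by folding: the $j$th letter of $x$ is $x^{(j)}:=(x_{-1-j},x_j)$. For a word $w$ over $\Omega$, let $S_w$ be the map $x\mapsto wx$. In the unfolded picture, $S_w$ inserts a block of length $2|w|$ at the origin.

\begin{lemma}\label{fold}
Suppose that $g$ and $g^{-1}$ in $\Aut(\Sigma^\Z)$ have radius $\rho$, and that $R\geq3\rho$. There is a bijection $(w,a)\mapsto(a',w')$ from $\Omega^R\times\Omega$ to $\Omega\times\Omega^R$ such that
\begin{equation}\label{commute}
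g(wax)=a'g(w'x)\quad\text{for all }x\in X.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta:X\to X$ delete the first folded letter. The letter $(gx)^{(j)}$ depends only on $x^{(0)},\dots,x^{(j+\rho)}$. For $j\geq\rho$ it is a function of $x^{(j-\rho)},\dots,x^{(j+\rho)}$ that does not depend on $j$. The same holds for $g^{-1}$, so $\theta^\rho g^{-1}\theta=\theta^{\rho+1}g^{-1}$.

Let $z=wax$. Then $a':=(gz)^{(0)}$ depends only on $wa$. The point $z':=g^{-1}\theta gz$ satisfies $\theta^\rho z'=\theta^{\rho+1}z$, and its first $\rho$ letters depend only on $z^{(0)},\dots,z^{(3\rho)}$. Hence $z'=w'x$, where $w'\in\Omega^R$ depends only on $wa$. This gives \eqref{commute}. By \eqref{commute}, the pair $(a',w')$ determines $(w,a)$, so the map is a bijection.
\end{proof}

Let $B=B(\Sigma)$ be the algebra of operators on $K[X]$ generated by $S_a$ and $S_a^*$ for $a\in\Omega$. This is the simple Leavitt algebra $L_K(1,n)$. It is $\Z$-graded, with $B_d$ spanned by the $S_wS_{w'}^*$ such that $|w|-|w'|=d$. Its core $C=C(\Sigma):=B_0$ is the algebraic tensor product of one copy of $M_\Sigma(K)$ for each position in $\Z$. Let $D_{\deg}$ be the derivation that multiplies $B_d$ by $d$.

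By \eqref{commute}, we have $g^{-1}S_{a'}g=\sum_{w'}S_{wa}S_{w'}^*$, where $(w,a)$ corresponds to $(a',w')$. There is a matching formula for $S_{a'}^*$. So $\Aut(\Sigma^\Z)$ acts on $B$ by the graded automorphisms ${}^gb:=gbg^{-1}$. It acts on derivations, and on $\HH^1(B)$, by $(g\cdot D)(b):={}^g\big(D({}^{g^{-1}}b)\big)$.

\begin{lemma}\label{facts}
\begin{enumerate}
\item[(a)] If a nonzero $b\in B_d$ commutes with $C$, then $d=0$ and $b$ is a scalar.
\item[(b)] If a nonzero $b\in B_d$ satisfies ${}^\sigma b=b$, then $d=0$ and $b$ is a scalar.
\item[(c)] If $g\in\Aut(\Sigma^\Z)$, $b\in B$ is nonzero, and the operator $gb$ commutes with $B$, then $g=\id$ and $b$ is a scalar.
\item[(d)] A derivation of $B$ of degree $d$ that vanishes on $C$ is zero if $d\neq0$, and is a multiple of $D_{\deg}$ if $d=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a nonzero $b\in B_d$ as a combination of elements $S_wS_{w'}^*$ with $|w'|=\ell$ fixed. Whether $bx\neq0$ depends only on $x_{-\ell},\dots,x_{\ell-1}$. So there is a cylinder set $U$, with all other coordinates free, on which $bx\neq0$. If $z$ occurs in $bx$, then
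\begin{equation}\label{tails}
z_{i+d}=x_i\ \text{ for }i\geq\ell,\qquad z_{i-d}=x_i\ \text{ for }i<-\ell.
\end{equation}
Note also that an operator commuting with every $S_wS_w^*$ is diagonal in the basis $X$.

For (a), $b$ is diagonal, so \eqref{tails} holds with $z=x$ for all $x\in U$. This forces $d=0$, and the centre of $C$ is $K$.

For (b), if $z$ occurs in $bx$, then $\sigma^kz$ occurs in $b\sigma^kx$ for all $k$. Both equations in \eqref{tails} therefore hold for all $i\in\Z$, and $\sigma^{2d}x=x$ for all $x\in U$. So $d=0$. Now $b$ is supported on a finite interval and on each of its translates, so it is a scalar.

For (c), the hypothesis says that $bu={}^{g^{-1}}u\,b$ for $u\in B$. It passes to the homogeneous components of $b$, so we may assume $b\in B_d$. As $gb$ is diagonal, \eqref{tails} holds with $z=g^{-1}x$ for all $x\in U$. Since $g^{-1}$ has a local rule, the first equation gives $g^{-1}=\sigma^{-d}$ and the second gives $g^{-1}=\sigma^d$. So $d=0$ and $g=\id$, and (a) applies.

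For (d), let $D$ be the derivation and put $z:=\sum_aD(S_a)S_a^*\in B_d$. Then
\begin{equation}\label{generator}
D(S_a)=zS_a\quad\text{and}\quad D(S_a^*)=-S_a^*z.
\end{equation}
For $u\in C$ we get $0=D(S_auS_{a'}^*)=[z,S_auS_{a'}^*]$. These elements span $C$, so the claim follows from (a).
\end{proof}

\section{The $2$-graph of a labelled graph}\label{Section-labelled}

We keep the notation of Section~\ref{Section-Leavitt}. A \emph{labelled graph} is a finite directed graph $E$ with a label $g_e\in\Aut(\Sigma^\Z)$ on each edge. The label $g_\mu$ of a path $\mu=e_1\cdots e_m$ is $g_{e_1}\cdots g_{e_m}$. We record $E$ by a matrix $A_E$ over the integral group ring of $\Aut(\Sigma^\Z)$: the entry $A_E(u,v)$ is the sum of the labels of the edges with range $u$ and source $v$. Replacing every label by $1$ gives the vertex matrix $|A_E|$. We call $E$ \emph{admissible} if it has an edge, it is strongly connected, and $\det(I-|A_E|)$ is coprime to $n-1$.

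\begin{definition}\label{def-graph}
Let $E$ be admissible, and choose $R$ such that Lemma~\ref{fold} applies to every label. The $2$-graph $\Lambda(E)$ has vertex set $E^0$. It has a red loop $(v,a)$ at $v$ for each $a\in\Omega$. It has a blue edge $(e,w)$, with the range and source of $e$, for each $e\in E^1$ and $w\in\Omega^R$. The factorisation rule is
\[
(e,w)(s(e),a)=(r(e),a')(e,w'),
\]
where $(w,a)\mapsto(a',w')$ is the bijection of Lemma~\ref{fold} for $g_e$.
\end{definition}

Let $Y:=E^\infty\times X$, and let $Y_v$ consist of the $(p,x)$ with $r(p)=v$. We let $B$ act on the second coordinate of $Y$. For a path $\mu$ in $E$, define $T_\mu:Y_{s(\mu)}\to Y_{r(\mu)}$ by
\[
T_\mu(p,x):=(\mu p,g_\mu x).
\]
Then $T_\mu b={}^{g_\mu}b\,T_\mu$ for $b\in B$.

\begin{proposition}\label{model}
Let $E$ be admissible and $\Lambda:=\Lambda(E)$.
\begin{enumerate}
\item[(a)] There is a homeomorphism $Y\cong\Lambda^\infty$ under which $(e,w)$ acts as $T_eS_w$ and $(v,a)$ acts as $S_a$ on $Y_v$. The pseudogroup consists of the maps that are locally of the form $T_\mu S_wS_{w'}^*T_\nu^*$.
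\item[(b)] The $2$-graph $\Lambda$ is aperiodic and strongly connected. The algebra $\KP_K(\Lambda)$ is purely infinite simple. It is the algebra of operators on $K[Y]$ generated by $B$ and the $T_e$ and $T_e^*$.
\item[(c)] Any nonempty clopen subset of $Y$ is mapped onto any other by an element of the pseudogroup.
\item[(d)] The homology groups of $\G_\Lambda$ vanish, and $C^*(\Lambda)\cong\mathcal{O}_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{commute}, the maps assigned to the edges in (a) respect the factorisation rule. So each $\lambda\in\Lambda$ gives a map $\tau_\lambda:Y_{s(\lambda)}\to Y_{r(\lambda)}$. The images of the edges of either colour partition $Y$ into clopen sets, and hence so do the images of the paths of any fixed degree. Each $y\in Y$ thus determines an infinite path, whose initial segments are the $\lambda$ with $y$ in the image of $\tau_\lambda$. This map $Y\to\Lambda^\infty$ is continuous and has dense image. It is injective because the blue initial segments of $(p,x)$ determine $p$ and the red ones determine $x$. So it is a homeomorphism, and it carries $\tau_\lambda$ to prefixing by $\lambda$.

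By induction on $m_1$, a path $\lambda$ of degree $(m_1,m_2)$ satisfies
\begin{equation}\label{normal}
\tau_\lambda=T_\mu S_w\quad\text{with }|\mu|=m_1\text{ and }|w|=Rm_1+m_2.
\end{equation}
Conversely, $T_e=\sum_{w\in\Omega^R}(T_eS_w)S_w^*$. This proves (a).

As $n-1\geq3$, we have $\det(I-|A_E|)\neq0$, so $E$ is not a single cycle. Each $Y_v$ therefore contains a point $(p,x)$ such that neither $p$ nor the folded sequence $x$ is eventually periodic. If $\tau_\lambda(p,x)=\tau_{\lambda'}(p,x)$, then \eqref{normal} shows that $\lambda$ and $\lambda'$ have the same degree, and hence are equal. So $\Lambda$ is aperiodic, and it is strongly connected because $E$ is. The rest of (b) follows from Theorem~\ref{CP} and (a), apart from pure infiniteness. That follows from \cite{L18}, since the algebra is simple and every vertex carries a red loop with an entrance.

For (c), write a nonempty clopen set as a disjoint union of images of maps $\tau_\lambda$. Let $c\in\N^{E^0}$ count these pieces according to $s(\lambda)$. Subdividing a piece with source $v$ along the red edges adds $n-1$ to $c_v$. Subdividing it along the blue edges adds row $v$ of $n^R|A_E|-I$ to $c$. By strong connectivity we can make every entry of $c$ positive, and red subdivisions let us keep it so. The rows of $|A_E|-I$ generate the finite group $(\Z/(n-1))^{E^0}$, so we can give $c$ any residue modulo $n-1$. After further red subdivisions, two given clopen sets have the same vector $c$. Matching their pieces proves (c).

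For (d), consider the Koszul complex of the commuting maps $I-n^R|A_E|^t$ and $(1-n)I$ on $\Z^{E^0}$. Its homology is that of $\G_\Lambda$ \cite{FKPS19}, and its even and odd homology are the $K$-groups of $C^*(\Lambda)$ \cite{E08}. The second map is injective, so the complex is quasi-isomorphic to the map $I-|A_E|^t$ on $(\Z/(n-1))^{E^0}$. This map is invertible, so all these groups vanish. The algebra $C^*(\Lambda)$ is unital, simple and nuclear, and satisfies the UCT \cite{KP00}. It is purely infinite because its vertex projections are infinite \cite{BCS15}. Hence it is isomorphic to $\mathcal{O}_2$ by \cite{P00}.
\end{proof}

By (a), the groupoid $\G_{\Lambda(E)}$ does not depend on $R$. We denote it by $\G(E)$. We now define the two $2$-graphs that we shall compare.

\begin{definition}\label{def-pair}
Let $\alpha\in\Aut(\Sigma_0^\Z)$. Put $P:=\Sigma_0\times\{0,1,2\}$ and fix $p_0\in\Sigma_0\times\{0\}$. Let $V$ be the $\mathbb{F}_2$-vector space with basis $P\setminus\{p_0\}$. Let $\iota:P\to V$ send $p_0$ to $0$ and every other letter to the corresponding basis vector; we apply $\iota$ to sequences letter by letter. Let $\hat\alpha$ act on $P^\Z$ as $\alpha\times\id$.

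Put $\Sigma:=P\times V$, and define automata on $\Sigma^\Z=P^\Z\times V^\Z$ by
\[
\hat\alpha(x,y):=(\hat\alpha x,y),\qquad\pi(x,y):=(x,\sigma y),\qquad\beta(x,y):=(x,y+\iota(x)).
\]
Let $h_0:=\pi\beta$, let $h_j:=\hat\alpha^j\beta$ for $j=1,2,3$, and let $c:=h_0+h_1+h_2$ in the group ring. Let $E_\alpha$ and $F_\alpha$ be the labelled graphs with matrices
\[
A_{E_\alpha}=(c+h_3)\qquad\text{and}\qquad A_{F_\alpha}=\begin{pmatrix}2&1&0\\0&2&h_3\\1&0&c\end{pmatrix}.
\]
We define $\Lambda_\alpha:=\Lambda(E_\alpha)$ and $\Gamma_\alpha:=\Lambda(F_\alpha)$.
\end{definition}

Both labelled graphs are strongly connected and have $\det(I-|A|)=-3$. Since $3$ divides $n$, both are admissible. The $2$-graphs $\Lambda_\alpha$ and $\Gamma_\alpha$ can be computed from a local rule for $\alpha$.

\section{Finite order and isomorphic groupoids}\label{Section-finite}

\begin{theorem}\label{finite}
If $\alpha$ has finite order, then the topological groupoids $\G_{\Lambda_\alpha}$ and $\G_{\Gamma_\alpha}$ are isomorphic.
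\end{theorem}

We prove this with moves on labelled graphs. If a vertex $v$ of $E$ carries no loop, let $E/v$ be the labelled graph on $E^0\setminus\{v\}$ with
\[
A_{E/v}(u,u'):=A_E(u,u')+A_E(u,v)A_E(v,u').
\]
Its edges are the edges of $E$ that avoid $v$ and the paths of length two through $v$.

\begin{lemma}\label{collapse}
Let $E$ be strongly connected, and let $v$ be a vertex without loops. If one of $E$ and $E/v$ is admissible, then so is the other, and $\G(E)\cong\G(E/v)$.
\end{lemma}

\begin{proof}
The graph $E/v$ is strongly connected, and $I-|A_{E/v}|$ is the Schur complement of an entry $1$ in $I-|A_E|$. This gives the first claim.

The space $(E/v)^\infty\times X$ is the clopen subset $Y\setminus Y_v$ of $Y$. Consider a germ of $T_\mu S_wS_{w'}^*T_\nu^*$ between points of this subset. If $s(\mu)=s(\nu)$ is not $v$, then $\mu$ and $\nu$ are paths in $E/v$. Otherwise the germ is also a germ of $T_{\mu e}\,{}^{g_e^{-1}}(S_wS_{w'}^*)\,T_{\nu e}^*$ for some edge $e$ with range $v$. Now $\mu e$ and $\nu e$ are paths in $E/v$, and the middle factor is locally of the form $S_{w_1}S_{w_2}^*$ by Lemma~\ref{fold}. Thus $\G(E/v)$ is the reduction of $\G(E)$ to $Y\setminus Y_v$. By Proposition~\ref{model}(c), this reduction is isomorphic to $\G(E)$.
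\end{proof}

\begin{lemma}\label{moves}
Let $E$ be admissible, and let $e$ be an edge with label $h$, range $u$ and source $v\neq u$. Let $A_{E'}-I$ be obtained from $A_E-I$ either by adding $h$ times row $v$ to row $u$, or by adding column $u$ times $h$ to column $v$. If $E'$ is strongly connected, then it is admissible and $\G(E')\cong\G(E)$.
\end{lemma}

\begin{proof}
For the row operation, form $\tilde E$ by replacing $v$ with two vertices $v'$ and $v''$. Edges with range $v$ get range $v''$. The edge $e$ gets source $v''$, and the other edges with source $v$ get source $v'$. Add one edge with label $1$, range $v'$ and source $v''$. Neither new vertex carries a loop, and we have $\tilde E/v'=E$ and $\tilde E/v''=E'$. The graph $\tilde E$ is strongly connected, because $E'$ is and $v''$ is both a range and a source. Now apply Lemma~\ref{collapse} twice.

For the column operation, split $u$ in the same way, with ranges and sources interchanged.
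\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
The group generated by $\hat\alpha$ and $\beta$ consists of maps
\[
(x,y)\mapsto\Big(\hat\alpha^jx,\ y+\sum_{i\in J}\iota(\hat\alpha^ix)\Big).
\]
It is finite because $\alpha$ has finite order. It contains $h_3$ and is generated by $h_1$ and $h_2$. So $h_3^{-1}$ is the value of infinitely many positive words in $h_1$ and $h_2$. For large $N$ we therefore have
\[
h_3(1+c+\dots+c^{N-1})=2+b,
\]
where $b$ has nonnegative coefficients. Put $q:=h_3c^N$.

We work with the matrices $A-I$. Start from $F_\alpha$, and apply the row operation of Lemma~\ref{moves} to each edge with range $2$ and source $3$. Repeat this for $N$ rounds. The result is the first of the matrices
\begin{align*}
M_1&=\begin{pmatrix}1&1&0\\2+b&1&q\\1&0&c-1\end{pmatrix},&
M_2&=\begin{pmatrix}1&1&0\\1+b&0&q\\1&0&c-1\end{pmatrix},\\
M_3&=\begin{pmatrix}0&1&0\\1+b&0&q\\1&0&c-1\end{pmatrix},&
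M_4&=\begin{pmatrix}1+b&1&q\\1+b&0&q\\1&0&c-1\end{pmatrix},\\
M_5&=\begin{pmatrix}b&1&q\\1+b&0&q\\1&0&c-1\end{pmatrix},&
M_6&=\begin{pmatrix}b&1&q\\1&-1&0\\1&0&c-1\end{pmatrix}.
\end{align*}
Each $M_i+I$ defines a strongly connected labelled graph, with edges labelled $1$ in positions $(1,2)$ and $(2,1)$. Adding row $1$ to row $2$ takes $M_2$ to $M_1$ and $M_6$ to $M_5$. Adding column $2$ to column $1$ takes $M_3$ to $M_2$ and $M_5$ to $M_4$. Adding row $2$ to row $1$ takes $M_3$ to $M_4$. By Lemma~\ref{moves}, all six graphs have groupoid isomorphic to $\G(F_\alpha)$.

In the graph of $M_6+I$, vertex $2$ has no loop. Removing it by Lemma~\ref{collapse} gives the first of the matrices
\[
\begin{pmatrix}2+b&q\\1&c\end{pmatrix},\qquad\begin{pmatrix}0&h_3\\1&c\end{pmatrix}.
\]
The first is obtained from the second by $N$ rounds of row operations, as above. Removing vertex $1$ from the second gives $E_\alpha$.
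\end{proof}

\section{Infinite order and outer derivations}\label{Section-infinite}

In this section we use the notation of Definition~\ref{def-pair}, and we regard Kumjian-Pask algebras as algebras of operators by Proposition~\ref{model}(b).

\begin{theorem}\label{infinite}
Let $K$ be any field.
\begin{enumerate}
\item[(a)] For every $\alpha$, the Lie algebra $\HH^1(\KP_K(\Gamma_\alpha))$ is not nilpotent.
\item[(b)] If $\alpha$ has infinite order, then $\HH^1(\KP_K(\Lambda_\alpha))$ is nilpotent.
\end{enumerate}
\end{theorem}

Part (a) needs only a loop with label $1$. For (b) we restrict derivations to $B$. We first show that the labels of $E_\alpha$ satisfy no positive relation, and that $\pi$ and $\beta$ fix few outer derivations of $B$.

\begin{lemma}\label{free}
If $\alpha$ has infinite order, then distinct paths in $E_\alpha$ have distinct labels.
\end{lemma}

\begin{proof}
The automata $\hat\alpha$ and $\pi$ commute, and the conjugate $\beta_{j,k}$ of $\beta$ by $\hat\alpha^j\pi^k$ is
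\[
(x,y)\mapsto\big(x,\ y+\sigma^k\iota(\hat\alpha^{-j}x)\big).
\]
A word of length $m$ in $h_0,\dots,h_3$ defines a walk $(j_1,k_1),\dots,(j_m,k_m)$ from the origin in $\N^2$, where $h_0$ is the step $(0,1)$ and $h_j$ is the step $(j,0)$ for $j\geq1$. The value of the word is $\beta_{j_1,k_1}\cdots\beta_{j_m,k_m}\hat\alpha^{j_m}\pi^{k_m}$. As $j_t+k_t$ increases strictly, the set of points visited determines the word.

Suppose that two distinct words have the same value. The first coordinate and the dependence on $y$ show that their walks have the same endpoint. Let $Z\neq\emptyset$ be the symmetric difference of the two sets of points visited. Then
\[
\sum_{(j,k)\in Z}\iota\big((\hat\alpha^{-j}x)_k\big)=0\quad\text{for all }x\in P^\Z.
\]
Choose $k$ such that $J:=\{j:(j,k)\in Z\}$ is nonempty. Take $x=(x',x'')$, where $x'\in\Sigma_0^\Z$ is arbitrary and $x''$ is $1$ at $k$ and $0$ elsewhere. Looking at the basis vectors in $\Sigma_0\times\{1\}$, we see that each letter occurs an even number of times among the $(\alpha^{-j}x')_k$ with $j\in J$.

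We may replace $x'$ by its images under powers of $\sigma$ and $\alpha$. Put $\ell:=\max J-\min J$. It follows that in every sequence $\big((\alpha^{-j}x')_i\big)_{j\in\Z}$, each term is a fixed function of the preceding $\ell$ terms. A two-sided sequence with this property is periodic, with period at most $|\Sigma_0|^\ell$. So $\alpha$ has finite order, a contradiction.
\end{proof}

\begin{lemma}\label{rigid}
Let $\mathfrak{h}$ be the Lie algebra of classes in $\HH^1(B)$ fixed by $\pi$ and $\beta$. Then $[\mathfrak{h},[\mathfrak{h},\mathfrak{h}]]=0$.
\end{lemma}

\begin{proof}
We have $K[X]=K[P^\Z]\otimes K[V^\Z]$ and $B_d=B(P)_d\otimes B(V)_d$, and $\pi$ acts as $1\otimes\sigma$. We view $C(P)$ and $C(V)$ as subalgebras of $C$. Since $B$ is finitely generated, a derivation is a finite sum of homogeneous ones. The action is graded, so the components of a fixed class are fixed. Let $D$ be a derivation of degree $d$ whose class lies in $\mathfrak{h}$.

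\emph{Step 1: the automaton $\pi$.} Write $\pi\cdot D-D=\ad b$ with $b\in B_d$. Let $N:=\{{}^\sigma u-u:u\in B(V)_d\}$, and let $N'$ be a linear complement of $N$ in $B(V)_d$. Subtracting $\ad b'$ from $D$ subtracts ${}^\pi b'-b'$ from $b$. So we may assume that $b\in B(P)_d\otim N'$.

Each $u\in C(P)$ is fixed by $\pi$, so ${}^\pi D(u)-D(u)=[b,u]$. The left side lies in $B(P)_d\otimes N$ and the right side in $B(P)_d\otimes N'$. Hence both vanish. By Lemma~\ref{facts}(b), $D(u)=0$ if $d\neq0$, and $D(u)\in C(P)$ if $d=0$. In both cases, for $u'\in C(V)$ we have $[D(u'),u]=-[u',D(u)]=0$. By Lemma~\ref{facts}(a), $D(u')=0$ if $d\neq0$, and $D(u')\in C(V)$ if $d=0$.

If $d\neq0$, Lemma~\ref{facts}(d) now gives $D=0$. So every class in $\mathfrak{h}$ has a representative $D$ of degree $0$ that preserves $C(P)$ and $C(V)$.

\emph{Step 2: the automaton $\beta$.} For such a $D$, write $\beta\cdot D-D=\ad b$, where $b\in C$ is supported on the positions in $[-\ell,\ell)$. Fix a position $i$ outside this interval. As $\beta$ acts letter by letter, we have
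\begin{equation}\label{far}
{}^\beta D(u)=D({}^\beta u)\quad\text{for all $u$ supported at }i.
\end{equation}
Let $e_{pq}\in C(P)$ be the matrix units at $i$, and let $W_v\in C(V)$ be translation by $v\in V$ at $i$. Then ${}^\beta e_{pq}=e_{pq}W_{\iota(p)-\iota(q)}$.

View operators as matrices indexed by $P^\Z$ whose entries act on $K[V^\Z]$. For $u\in C(P)$, the $(x',x)$ entry of ${}^\beta u$ is the scalar $u_{x',x}$ times translation by $\iota(x')-\iota(x)$. As $\iota$ is injective, the elements of $C(P)$ fixed by $\beta$ are diagonal. By \eqref{far}, $D(e_{pp})$ is such an element, so it commutes with $e_{pp}$. An idempotent that commutes with its derivative has derivative zero. Thus $D(e_{pp})=0$.

Next, put $W:=W_{\iota(p)-\iota(q)}$. By \eqref{far},
\[
{}^\beta D(e_{pq})=D(e_{pq})W+e_{pq}D(W).
\]
Take the $(x',x)$ entry, where $x'_i=p$, $x_i=q$, and $x'$ agrees with $x$ elsewhere. The first two terms have the same entry, and the last has entry $D(W)\in C(V)$. So $D(W)=0$.

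The differences $\iota(p)-\iota(q)$ generate $V$. Hence $D$ vanishes on the commutative algebra $M_i$ spanned by the $e_{pp}W_v$. This algebra is its own commutant in $M_\Sigma(K)$. Indeed, this is true of the diagonal matrices and of the regular representation of the abelian group $V$.

\emph{Step 3: commutators.} For $I\subseteq\N$, let $C^I$ consist of the elements of $C$ supported on the folded letters indexed by $I$. The map $\varphi(u):=\sum_aS_auS_a^*$ sends $C^I$ to $C^{I+1}$. Let $z\in C$ be as in \eqref{generator}, and increase $\ell$ so that $z\in C^{[0,\ell)}$. By \eqref{generator},
\[
D(u)=[z_m,u]\ \text{ for }u\in C^{[0,m)},\quad\text{where }z_m:=z+\varphi(z)+\dots+\varphi^{m-1}(z).
\]
In particular, $D$ enlarges a supporting interval by at most $\ell$ on each side.

Let $j\geq3\ell$, and put $I:=[j-2\ell,j+2\ell]$ and $J:=[j-\ell,j+\ell]$. Let $M\subseteq C^I$ be the tensor product of the algebras $M_i$ over the positions that make up $I$. For large $m$, Step 2 shows that $z_m$ commutes with $M$, so $z_m\in M\otimes C^{\N\setminus I}$. Choose a linear functional $\omega$ on $C^{\N\setminus I}$ with $\omega(1)=1$, and put $y:=(\id\otimes\omega)(z_m)\in M$. The map $\id\otimes\omega$ is a $C^I$-bimodule retraction onto $C^I$, and $D(C^J)\subseteq C^I$. Hence $D=\ad y$ on $C^J$.

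Let $D'$ be a second representative as in Step 1, and take $\ell$ large enough for both. Then $D'=\ad y'$ on $C^J$ for some $y'\in M$. Both derivations map $C^{\{j\}}$ into $C^J$, and $[y,y']=0$. So $[D,D']$ vanishes on $C^{\{j\}}$ for every $j\geq3\ell$.

It follows that $[D,D']$ preserves the commutant $C^{[0,3\ell)}$ of these algebras in $C$. This commutant is a full matrix algebra, so $[D,D']$ agrees on it with $\ad u$ for some $u\in C^{[0,3\ell)}$. Now $[D,D']-\ad u$ vanishes on $C$, and by Lemma~\ref{facts}(d) it is a multiple of $D_{\deg}$. Since $D_{\deg}$ commutes with all derivations of degree $0$, the lemma follows.
\end{proof}

Now let $\A:=\KP_K(\Lambda_\alpha)$. The graph $E_\alpha$ has one vertex, so $T_e^*T_f=\delta_{e,f}$ and $\sum_eT_eT_e^*=1$. The algebra $\A$ is the increasing union of the $B$-bimodules
\[
\A_N:=\sum_{|\mu|,|\nu|\leq N}T_\mu T_\nu^*B.
\]
Let $\Delta$ be the span of the idempotents $T_\mu T_\mu^*$. It is commutative and commutes with $B$.

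\begin{lemma}\label{restrict}
\begin{enumerate}
\item[(a)] Every class in $\HH^1(\A)$ contains a derivation that preserves $B$.
\item[(b)] If $u\in\A$ and $\ad u$ preserves $B$, then $\ad u$ restricts to an inner derivation of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $N$, take distinct edges $e$ and $f$. Put $T:=T_{e^Nf}$ and $g:=g_{e^Nf}$. If $|\mu|\leq N$, then $T_\mu^*T$ is zero or equals $T_{e^if}$ for some $i$. As $T_{e^if}^*T_{e^jf}=\delta_{i,j}$, we get $T^*\A_NT\subseteq B$.

For (a), let $D$ be a derivation of $\A$. Since $B$ is finitely generated, $D(B)\subseteq\A_N$ for some $N$. Applying $D$ to $b=T^*({}^gb)T$ and to $1=T^*T$ gives
\[
D(b)+[T^*D(T),b]=T^*D({}^gb)T\in B\quad\text{for }b\in B.
\]

For (b), choose $N$ with $u\in\A_N$, and let $D$ be the restriction of $\ad u$ to $B$. Then $(g^{-1}\cdot D)(b)=T^*[u,{}^gb]T=[T^*uT,b]$, and $T^*uT\in B$. So $g^{-1}\cdot D$ is inner, and hence so is $D$.
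\end{proof}

\begin{lemma}\label{intertwine}
Suppose that $\alpha$ has infinite order. Let $e$ and $f$ be edges of $E_\alpha$, put $h:=g_e^{-1}g_f$, and let $u\in\A$ satisfy $ub={}^hb\,u$ for all $b\in B$. Then $u=0$ if $e\neq f$, and $u\in\Delta$ if $e=f$.
\end{lemma}

\begin{proof}
Let $Q$ be the set of paths in $E_\alpha^\infty$ that are not eventually periodic. The simple algebra $\A$ acts faithfully on the submodule $K[Q\times X]$. View $u$ as a matrix $(u_{q,p})$ indexed by $Q$ whose entries act on $K[X]$. By hypothesis, each $h^{-1}u_{q,p}$ commutes with $B$.

Write $u$ as a finite sum $\sum T_\mu T_\nu^*b_{\mu,\nu}$. Then $u_{q,p}$ is the sum of $g_\mu g_\nu^{-1}b_{\mu,\nu}$ over the pairs such that $q=\mu z$ and $p=\nu z$ for some $z$. Because $p$ is not eventually periodic, of any two such pairs one is obtained from the other by appending a common path. So $g_\mu g_\nu^{-1}$ is the same for all of them, and $u_{q,p}=g_\mu g_\nu^{-1}b$ for some $b\in B$.

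If $u_{q,p}\neq0$, Lemma~\ref{facts}(c) shows that $b$ is a scalar and $g_{e\mu}=g_{f\nu}$. By Lemma~\ref{free}, we get $e=f$ and $\mu=\nu$, so $q=p$. Thus $u=0$ if $e\neq f$. If $e=f$, then $u$ is diagonal with scalar entries. The entry $u_{p,p}$ is the sum of the $b_{\mu,\mu}$ over the initial segments $\mu$ of $p$. It depends on a bounded initial segment of $p$, so $u\in\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{infinite}]
For (a), let $f$ be a loop of $F_\alpha$ with label $1$. For $k=0,1$, the element $z_k:=T_f^{k+1}T_f^*$ commutes with $B$ and with the vertex idempotents. Let $D_k$ vanish on the vertices and on the red generators, and put
\[
D_k(s_\lambda):=z_ks_\lambda,\qquad D_k(s_{\lambda^*}):=-s_{\lambda^*}z_k
\]
for each blue edge $\lambda$. This respects \eqref{CK} and \eqref{squares}, so it defines a derivation of $\KP_K(\Gamma_\alpha)$. We have $D_k(T_f)=T_f^{k+1}$, and $D_k(T_e)=0$ for $e\neq f$. By \eqref{CK}, a derivation that vanishes on the vertices is determined by its values on the edges. Hence $[D_0,D_1]=D_1$.

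The partial bijection $T_f$ fixes a point $y=(fff\cdots,x)$. So for any $u$, the coefficient of $y$ in $(uT_f-T_fu)y$ is zero. But $D_1(T_f)y=y$. Thus $D_1$ is not inner, and the Lie algebra is not nilpotent.

For (b), Lemma~\ref{restrict} shows that restriction defines a Lie algebra homomorphism $\operatorname{res}:\HH^1(\A)\to\HH^1(B)$. Let $D$ be a derivation that preserves $B$, and put $u_{e,f}:=T_e^*D(T_f)$. Apply $D$ to $T_fb={}^{g_f}b\,T_f$ and multiply on the left by $T_e^*$. This gives
\begin{equation}\label{cocycle}
u_{e,f}\,b-{}^{g_e^{-1}g_f}b\;u_{e,f}=\delta_{e,f}\big(g_f^{-1}\cdot D|_B-D|_B\big)(b)\quad\text{for }b\in B.
\end{equation}
Taking $e=f$ and using Lemma~\ref{restrict}(b), we see that every label fixes the class of $D|_B$. The group generated by the labels contains $\pi$ and $\beta$. So $\operatorname{res}$ takes values in the Lie algebra $\mathfrak{h}$, which is nilpotent by Lemma~\ref{rigid}. It remains to show that the kernel of $\operatorname{res}$ is central.

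By \eqref{cocycle} and Lemma~\ref{intertwine}, $u_{e,f}=0$ for $e\neq f$. By Lemma~\ref{restrict}(b), $u_f:=u_{f,f}$ is the sum of an element of $B$ and an element that commutes with $B$. Using Lemma~\ref{intertwine} again, we obtain
\[
D(T_f)=T_fu_f\quad\text{and}\quad D(T_f^*)=-u_fT_f^*,\quad\text{with }u_f\in B+\Delta.
\]
As $u_f$ commutes with $\Delta$, we have $D(T_fvT_f^*)=T_fD(v)T_f^*$ for $v\in\Delta$. So $D(\Delta)=0$ by induction.

A class in the kernel has a representative $D'$ with $D'(B)=0$. Its elements $u_f'$ commute with $B$ by \eqref{cocycle}, so they lie in $\Delta$. Then $[D,D']$ vanishes on $B$, and
\[
[D,D'](T_f)=T_f\big([u_f,u_f']+D(u_f')-D'(u_f)\big)=0.
\]
Hence $[D,D']=0$, as we needed.
\end{proof}

\section{The undecidability theorem}\label{Section-main}

Let $\mathcal{C}$ be the class of finite, aperiodic, strongly connected $2$-graphs that have at most three vertices, have $C^*$-algebra $\mathcal{O}_2$, and have purely infinite simple Kumjian-Pask algebra over every field.

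\begin{theorem}[The undecidability theorem]\label{main}
Let $K$ be a field. For each of the following conditions, there is no algorithm that decides it for all $\Lambda,\Gamma\in\mathcal{C}$:
\begin{enumerate}
\item[(a)] $\G_\Lambda$ and $\G_\Gamma$ are isomorphic;
\item[(b)] $\KP_K(\Lambda)$ and $\KP_K(\Gamma)$ are isomorphic;
\item[(c)] $\KP_K(\Lambda)$ and $\KP_K(\Gamma)$ are Morita equivalent;
\item[(d)] $\KP_K(\Lambda)$ and $\KP_K(\Gamma)$ are derived equivalent.
\end{enumerate}
Indeed, for $\Lambda=\Lambda_\alpha$ and $\Gamma=\Gamma_\alpha$, each condition holds if and only if $\alpha$ has finite order.
\end{theorem}

\begin{proof}
Both $\Lambda_\alpha$ and $\Gamma_\alpha$ can be computed from $\alpha$, and they lie in $\mathcal{C}$ by Proposition~\ref{model}. If $\alpha$ has finite order, then (a) holds by Theorem~\ref{finite}. Theorem~\ref{CP} shows that (a) implies (b), and (b)$\Rightarrow$(c)$\Rightarrow$(d) is immediate. If (d) holds, then the two Lie algebras $\HH^1$ are isomorphic, so $\alpha$ has finite order by Theorem~\ref{infinite}. Now apply Theorem~\ref{KO}.
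\end{proof}

Since \eqref{CK} and \eqref{squares} give explicit finite presentations, we obtain:

\begin{corollary}
Let $K$ be a field. No algorithm decides, from two finite presentations with integer coefficients of simple $K$-algebras, whether the algebras are isomorphic.
\end{corollary}

\section{Finitely presented simple groups}\label{Section-groups}

\begin{theorem}\label{groups}
No algorithm decides, from two finite presentations of simple groups, whether the groups are isomorphic.
\end{theorem}

We use the following results of Matui and Li.

\begin{theorem}\label{full}
Let $\G$ and $\G'$ be second-countable, Hausdorff, effective, minimal ample groupoids whose unit spaces are Cantor sets.
\begin{enumerate}
\item[(a)] The groups $[[\G]]$ and $[[\G']]$ are isomorphic if and only if $\G$ and $\G'$ are \cite[Theorem~3.10]{M15}.
\item[(b)] If $\G$ is purely infinite, then the commutator subgroup of $[[\G]]$ is simple \cite[Theorem~4.16]{M15}, and there is an exact sequence \cite{Li25}
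\[
H_0(\G)\otimes\Z/2\longrightarrow[[\G]]_{\mathrm{ab}}\longrightarrow H_1(\G)\longrightarrow0.
\]
\end{enumerate}
\end{theorem}

For the rest of this section, $E$ is an admissible labelled graph, $\Lambda:=\Lambda(E)$ and $G:=[[\G_\Lambda]]$. By Proposition~\ref{model}(c) and (d), the groupoid $\G_\Lambda$ is purely infinite and has zero homology. So $G$ is simple. To compute a presentation of $G$, we let it act on a $2$-complex.

A \emph{chart of type} $v$ is an element of the pseudogroup with domain $Y_v$. A \emph{basis} is a finite set of charts whose images partition $Y$. To \emph{expand} a basis at a chart $U$ of type $v$, in a given colour, is to replace $U$ by the charts $U\tau_e$, where $e$ runs over the edges of that colour with range $v$. This increases the number of charts.

Let $\X$ have the bases as vertices, and an edge for each expansion. We attach $2$-cells of two kinds.
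\begin{enumerate}
\item[(i)] Two expansions at distinct charts of a basis can be made in either order. We fill the resulting \emph{square}.
\item[(ii)] We can expand $U$ in blue and then all the new charts in red, or expand $U$ in red and then all the new charts in blue. Both routes replace $U$ by the $U\tau_\lambda$ with $d(\lambda)=(1,1)$. For each choice of the orders in which the new charts are expanded, we fill the resulting \emph{polygon}.
\end{enumerate}
The group $G$ acts on $\X$ by composition on the left.

\begin{lemma}\label{simply}
The complex $\X$ is connected and simply connected.
\end{lemma}

\begin{proof}
Call an edge path \emph{increasing} if it is a sequence of expansions. The \emph{standard expansion} of a chart to degree $m\in\N^2$ consists of $m_1$ complete rounds of blue expansions followed by $m_2$ complete rounds of red ones. Because of the squares, reordering expansions at unrelated charts does not change the homotopy class of a path. Because of the polygons, a red round and a blue round can be interchanged. So one expansion in the colour of degree $m'\leq m$, followed by standard expansions of the new charts to degree $m-m'$, is homotopic to the standard expansion to degree $m$.

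Let $\gamma$ be an increasing path from $a$ to $b$. Each chart of $b$ is $U\tau_\lambda$ for a unique $U\in a$ and, by aperiodicity, a unique $\lambda$. Choose $m$ dominating all these $d(\lambda)$. Follow $\gamma$ by the standard expansion of each $U\tau_\lambda$ to degree $m-d(\lambda)$. By induction on the length of $\gamma$, the result is homotopic to the standard expansion of all charts of $a$ to degree $m$. Hence any two increasing paths from $a$ to $b$ are homotopic.

If $U$ is a chart and $d(\lambda)$ is large, then $U\tau_\lambda=\tau_\mu$ for some path $\mu$. So every basis has an increasing path to $\{\tau_\lambda:\lambda\in\Lambda^m\}$ for all large $m$, and $\X$ is connected. Given a closed edge path, join each of its vertices to one such basis by an increasing path. The resulting triangles are null-homotopic by the previous paragraph.
\end{proof}

Let $\X_N$ consist of the cells all of whose vertices have at most $N$ charts. Put
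\[
k:=\max_{v\in E^0}|v\Lambda^{(1,1)}|\quad\text{and}\quad N_0:=4k+n|E^0|.
\]

\begin{lemma}\label{truncate}
The complex $\X_{N_0}$ is connected and simply connected.
\end{lemma}

\begin{proof}
By Lemma~\ref{simply}, it is enough to show that $\X_N$ is a retract of $\X_{N+1}$ for every $N\geq N_0$. Let $b$ be a basis with $N+1$ charts. Every cell has a unique largest vertex and a unique smallest vertex. If the largest is $b$, the \emph{support} of the cell is the set of charts of $b$ that do not belong to the smallest. An edge with largest vertex $b$ is a \emph{contraction}. Contractions and polygons have supports of size at most $k$. Two contractions lie on a square, necessarily unique, exactly when their supports are disjoint.

Let $L$ be the graph whose vertices are the contractions of $b$ and whose edges are the $2$-cells with largest vertex $b$. Define $\psi:L\to\X_N$ by sending a contraction to its other endpoint, and a $2$-cell to the part of its boundary outside the two edges at $b$. Then $\X_{N+1}$ is obtained from $\X_N$ by attaching the cone on $L$ along $\psi$, for each $b$. So it suffices to prove that $\psi$ is null-homotopic.

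Let $Q$ be a $2$-cell with largest vertex $b$, and let $\kappa$ be a contraction whose support is disjoint from that of $Q$. The edge $Q$ and the vertex $\kappa$ span a triangle in $L$ whose other two sides are squares. Consider $Q$, its copy in which $\kappa$ has been undone, and the squares joining corresponding edges of these two cells. They form the boundary of a prism. Exactly three of its faces contain $b$, and the others give a null-homotopy in $\X_N$ of the image of the triangle. So $\psi$ extends to the complex $L^+$ obtained by filling all such triangles.

Any $n$ charts of one type in $b$ arise from a red expansion: index them as $U_a$ for $a\in\Omega$, and take the chart $\bigsqcup_aU_aS_a^*$. By the choice of $N_0$, any four subsets of $b$ of size at most $k$ therefore miss the support of some contraction. Thus $L^+$ is nonempty and connected, and each polygon edge is homotopic in $L^+$ to a path of two square edges. A path of three square edges is homotopic to a path of two, and a closed path of at most three square edges can be coned off. Hence $L^+$ is simply connected, and so $\psi$ is null-homotopic on the graph $L$.
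\end{proof}

\begin{proposition}\label{presentation}
There is an algorithm that computes, from an admissible labelled graph $E$, a finite presentation of the simple group $[[\G(E)]]$.
\end{proposition}

\begin{proof}
The group $G$ acts on $\X_{N_0}$ without inverting edges. Two bases lie in the same orbit exactly when they have equally many charts of each type. Every nonzero vector of multiplicities occurs, by Proposition~\ref{model}(c). The stabiliser of a basis is the finite group of type-preserving permutations of its charts. Only finitely many cells have a given smallest vertex, and they can be listed.

Charts and elements of $G$ are given by finite lists of maps $\tau_\lambda\tau_\mu^*$. By refining these lists, we can compose them, invert them and test them for equality. So we can compute representatives for the finitely many orbits of cells of $\X_{N_0}$, with the vertex representatives spanning a tree. We can also compute their stabilisers, and an element of $G$ taking any given cell to its representative.

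For an action on a simply connected complex, \cite[Theorem~1]{B84} writes down a presentation from these data. Its generators are the vertex stabilisers and one element for each orbit of edges. Its further relations come from the tree, the edge stabilisers and the orbits of $2$-cells. Lemma~\ref{truncate} shows that this applies, and the presentation is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
Given $\alpha$, Proposition~\ref{presentation} computes finite presentations of the simple groups $[[\G_{\Lambda_\alpha}]]$ and $[[\G_{\Gamma_\alpha}]]$. By Theorem~\ref{full}(a) and Theorem~\ref{main}, these groups are isomorphic if and only if $\alpha$ has finite order. The result follows from Theorem~\ref{KO}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA05} G. Abrams and G. Aranda Pino, \emph{The Leavitt path algebra of a graph}, J. Algebra \textbf{293} (2005).

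\bibitem{ALPS11} G. Abrams, A. Louly, E. Pardo and C. Smith, \emph{Flow invariants in the classification of Leavitt path algebras}, J. Algebra \textbf{333} (2011).

\bibitem{AC13} P. Ara and G. Corti\~nas, \emph{Tensor products of Leavitt path algebras}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem{AMP07} P. Ara, M. A. Moreno and E. Pardo, \emph{Nonstable $K$-theory for graph algebras}, Algebr. Represent. Theory \textbf{10} (2007).

\bibitem{ACaHR13} G. Aranda Pino, J. Clark, A. an Huef and I. Raeburn, \emph{Kumjian-Pask algebras of higher-rank graphs}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem{BB17} J. Belk and C. Bleak, \emph{Some undecidability results for asynchronous transducers and the Brin-Thompson group $2V$}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{BD26} B. Bilich and A. Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.

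\bibitem{BS05} M. Boyle and M. C. Sullivan, \emph{Equivariant flow equivalence for shifts of finite type, by matrix equivalence over group rings}, Proc. London Math. Soc. \textbf{91} (2005).

\bibitem{BCS15} J. Brown, L. O. Clark and A. Sierakowski, \emph{Purely infinite $C^*$-algebras associated to \'etale groupoids}, Ergodic Theory Dynam. Systems \textbf{35} (2015).

\bibitem{B84} K. S. Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra \textbf{32} (1984).

\bibitem{B87} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987).

\bibitem{CP17} L. O. Clark and Y. E. P. Pangalela, \emph{Kumjian-Pask algebras of finitely aligned higher-rank graphs}, J. Algebra \textbf{482} (2017). Numbering follows the arXiv version of December 2015.

\bibitem{CH24} G. Corti\~nas and R. Hazrat, \emph{Classification conjectures for Leavitt path algebras}, arXiv:2401.04262.

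\bibitem{E08} D. G. Evans, \emph{On the $K$-theory of higher rank graph $C^*$-algebras}, New York J. Math. \textbf{14} (2008).

\bibitem{FKPS19} C. Farsi, A. Kumjian, D. Pask and A. Sims, \emph{Ample groupoids: equivalence, homology, and Matui's HK conjecture}, M\"unster J. Math. \textbf{12} (2019).

\bibitem{FMWZ13} M. G. Fluch, M. Marschler, S. Witzel and M. C. B. Zaremsky, \emph{The Brin-Thompson groups $sV$ are of type $F_\infty$}, Pacific J. Math. \textbf{266} (2013).

\bibitem{F84} J. Franks, \emph{Flow equivalence of subshifts of finite type}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem{KO08} J. Kari and N. Ollinger, \emph{Periodicity and immortality in reversible computing}, Mathematical Foundations of Computer Science 2008, Lecture Notes in Comput. Sci. 5162, Springer, 2008.

\bibitem{K04} B. Keller, \emph{Hochschild cohomology and derived Picard groups}, J. Pure Appl. Algebra \textbf{190} (2004).

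\bibitem{KR90} K. H. Kim and F. W. Roush, \emph{On the automorphism groups of subshifts}, Pure Math. Appl. Ser. B \textbf{1} (1990).

\bibitem{KP00} A. Kumjian and D. Pask, \emph{Higher rank graph $C^*$-algebras}, New York J. Math. \textbf{6} (2000).

\bibitem{L18} H. Larki, \emph{Purely infinite simple Kumjian-Pask algebras}, Forum Math. \textbf{30} (2018).

\bibitem{Li21} X. Li, \emph{Left regular representations of Garside categories II. Finiteness properties of topological full groups}, preprint, 2021.

\bibitem{Li25} X. Li, \emph{Ample groupoids, topological full groups, algebraic $K$-theory spectra and infinite loop spaces}, Forum Math. Pi \textbf{13} (2025).

\bibitem{MM14} K. Matsumoto and H. Matui, \emph{Continuous orbit equivalence of topological Markov shifts and Cuntz-Krieger algebras}, Kyoto J. Math. \textbf{54} (2014).

\bibitem{M15} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. \textbf{705} (2015).

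\bibitem{Mi92} C. F. Miller III, \emph{Decision problems for groups---survey and reflections}, Algorithms and Classification in Combinatorial Group Theory, Springer, 1992.

\bibitem{N95} M. Nasu, \emph{Textile systems for endomorphisms and automorphisms of the shift}, Mem. Amer. Math. Soc. \textbf{114} (1995).

\bibitem{P00} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. \textbf{5} (2000).

\bibitem{R95} M. R{\o}rdam, \emph{Classification of Cuntz-Krieger algebras}, $K$-Theory \textbf{9} (1995).

\end{thebibliography}

\end{document}
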